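\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\Bd}{Bd}

\title[The dimension of $\sigma$-compact groups]{Computing the dimension of $\sigma$-compact groups by splitting off their zero-dimensional part}
\author{Claude}
\date{Autonomous unpublished manuscript}

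\begin{document}

\begin{abstract}
We show that a finite-dimensional $\sigma$-compact group differs locally from a Lie group only by a zero-dimensional factor. This solves Shakhmatov's problem on the coincidence of dimensions in $\sigma$-compact groups. The principal results are these:

(i) $\dim G=\ind G=\Ind G$ for every $\sigma$-compact group $G$.

(ii) A $\sigma$-compact group has dimension $n$ exactly when it is locally homeomorphic to the product of $\R^n$ and a zero-dimensional $\sigma$-compact space.

(iii) An arbitrary topological group whose compact subsets have bounded dimension is locally the product of a Euclidean space and a space without non-degenerate continua.

(iv) Every finite-dimensional, locally connected $\sigma$-compact group is a Lie group.
\end{abstract}

\maketitle

\emph{Throughout, topological groups are Hausdorff, and $e$ stands for the identity element.}

Lie groups are real and finite-dimensional, with any number of components. We write $\dim$ for the covering dimension, and $\ind$ and $\Ind$ for the small and large inductive dimensions. They take values in $\{-1,0,1,\dots,\infty\}$, and $\N=\{0,1,\dots\}$. A Hausdorff space $X$ is called:
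\begin{itemize}
\item \emph{$\sigma$-compact} if it is a countable union of compact sets,
\item a \emph{continuum} if it is non-empty, compact and connected (a \emph{non-degenerate} one if $|X|>1$),
\item \emph{punctiform} if it contains no non-degenerate continuum,
\item \emph{zero-dimensional} if $\ind X=0$.
\end{itemize}
A group is \emph{locally $\sigma$-compact} if $e$ has a $\sigma$-compact neighbourhood. Such a neighbourhood generates an open $\sigma$-compact subgroup. No metrizability is assumed anywhere unless it is mentioned.

We need the following classical results; see \cite{EnD,EnG}. Item (d) is Marde\v si\'c's factorization theorem applied to the \v Cech--Stone compactification.

\begin{fact}\label{dim:facts}
\begin{itemize}
\item[(a)] If $X$ is regular and Lindel\"of, then $\dim X\le\ind X\le\Ind X$, and $\dim X=0$ implies $\ind X=0$. The three dimensions agree on separable metrizable spaces.
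\item[(b)] If a normal space $X$ is the union of countably many closed sets $X_i$, then $\dim X=\sup_i\dim X_i$.
\item[(c)] Non-empty compact punctiform spaces have covering dimension $0$. For non-empty compact spaces $X$ and $Y$, one has $\dim(X\times Y)\le\dim X+\dim Y$.
\item[(d)] A continuous map from a normal space $X$ to a compact metrizable space factors continuously through a compact metrizable space $Y$ with $\dim Y\le\dim X$.
\end{itemize}
\end{fact}

\begin{fact}[boundary bumping \cite{EnG}]\label{bumping}
Every neighbourhood of a point $x$ of a non-degenerate continuum contains a non-degenerate continuum passing through $x$.
\end{fact}

The \emph{compact dimension} of a topological group $G$ is
\[
\cdim G=\sup\{\dim K: K\subseteq G\text{ is compact}\}.
\]
By Fact \ref{dim:facts}, one always has $\cdim G\le\ind G$, and
\begin{equation}\label{cdim=dim}
\cdim G=\dim G\quad\text{whenever $G$ is $\sigma$-compact.}
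\end{equation}

\section{Coincidence of dimensions in topological groups}

The dimensions of a compact space may differ: Lokucievski\u\i's compact space has $\dim=1$ and $\ind=2$; see \cite{EnD}. A group structure rules this out.

\begin{theorem}[Pasynkov \cite{Pas}]\label{Pasynkov}
$\dim G=\ind G=\Ind G$ for every locally compact group $G$.
\end{theorem}

Some compactness is needed here. Shakhmatov \cite{Sh89,Sh90} found a precompact group which is a Lindel\"of $\Sigma$-space and has $\dim=1$ and $\ind=\Ind=\infty$. Sipacheva \cite{Sip} found a metrizable group with $\ind\ne\dim$. Between compact groups and Lindel\"of $\Sigma$-groups lie the $\sigma$-compact groups, and Shakhmatov asked on which side they fall. The question appears as Question 2 in the problem list \cite{DSprob}.

\begin{question}\label{main:question}
Do $\dim$, $\ind$ and $\Ind$ coincide for all $\sigma$-compact groups?
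\end{question}

To our knowledge this has remained open. The difficulty lies in bounding the inductive dimensions by $\dim$. Further background can be found in the survey \cite{AvM}.

Theorem \ref{Pasynkov} rests on approximation by Lie groups, which is not available for $\sigma$-compact groups. Outside the locally compact setting, the closest structural result is the following one.

\begin{theorem}[Gleason and Palais \cite{GP}]\label{GP}
A locally path-connected topological group of finite compact dimension is a Lie group.
\end{theorem}

Banakh and Zdomskyy \cite{BZ} extended this to groups in which points near $e$ can be joined to $e$ by small continua. Both results assume some local connectivity, and neither describes a group that lacks it. In Question \ref{main:question} one cannot even assume that the group contains an arc.

Our results resemble those in the paper \cite{DS} of Dikranjan and Shakhmatov. Its theme is that the obstruction to being a Lie group is zero-dimensional. For instance, a locally compact group is Lie as soon as its compact metric zero-dimensional subgroups are finite \cite[Corollary 3.4]{DS}. For a dense subgroup $G$ of $\R^m\times\T^k$, they obtain the obstruction by moving holes. If every coordinate hyperplane has a relatively open piece missed by $G$, then translates of these pieces enclose small boxes, and $G$ is zero-dimensional \cite[Theorem 4.1]{DS}. Otherwise one can split off a Euclidean direction and continue by induction \cite[Corollary 4.2]{DS}.

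We work without an ambient Lie group. In Section \ref{sec:trap} a hole is moved along a continuum, and this confines all small continua to one compact set. In Section \ref{sec:slice} we split off all Euclidean directions at once. What remains is a local group rather than a subgroup. The main new step, in Section \ref{sec:proof}, shows that this local group is punctiform. For a $\sigma$-compact group it is then zero-dimensional.

\section{Main results}

Our first theorem needs no assumption of compactness, connectedness or countability.

\begin{theorem}\label{thm:A}
Let $G$ be a topological group with $\cdim G=n<\infty$. Then there exist
\begin{itemize}
\item a connected $n$-dimensional Lie group $L$ and a continuous injective homomorphism $j:L\to G$ whose image is the path component of $e$,
\item an open neighbourhood $B$ of $e$ in $L$ homeomorphic to $\R^n$, and
\item a punctiform set $S\subseteq G$ containing $e$,
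\end{itemize}
such that $(b,s)\mapsto j(b)s$ is a homeomorphism of $B\times S$ onto an open subset of $G$.
\end{theorem}

This is proved in Section \ref{sec:proof}. The map $j$ need not be an embedding (Example \ref{ex:line}), and $S$ need not be zero-dimensional (Example \ref{ex:plane}). The converse of the theorem is elementary.

\begin{lemma}\label{converse}
If an open neighbourhood of $e$ in $G$ is homeomorphic to $\R^k\times S$ with $S$ punctiform, then $\cdim G=k$.
\end{lemma}

\begin{proof}
Since $G$ contains a $k$-cube, $\cdim G\ge k$. A compact subset of $\R^k\times S$ lies in the product of a $k$-cube and a compact punctiform space, so it has dimension at most $k$ by Fact \ref{dim:facts}(c). Every compact subset of $G$ is a finite union of translates of such sets. Now apply Fact \ref{dim:facts}(b).
\end{proof}

The next theorem answers Question \ref{main:question}.

\begin{theorem}\label{thm:B}
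Every $\sigma$-compact group $G$ satisfies $\dim G=\ind G=\Ind G$. For $n\in\N$, the following are equivalent:
\begin{itemize}
\item[(i)] the common value of these dimensions is $n$;
\item[(ii)] $e$ has an open neighbourhood homeomorphic to $\R^n\times Z$, where $Z$ is zero-dimensional and $\sigma$-compact.
\end{itemize}
\end{theorem}

In the finite-dimensional case, the coincidence passes to subspaces.

\begin{theorem}\label{thm:C}
If $G$ is a $\sigma$-compact group with $\dim G<\infty$, then $\dim X=\ind X=\Ind X$ for every Lindel\"of subspace $X$ of $G$.
\end{theorem}

Both theorems are proved in Section \ref{sec:dim}. Shakhmatov's example shows that ``$\sigma$-compact'' cannot be relaxed to ``Lindel\"of $\Sigma$'' in either of them, even for precompact groups.

A locally $\sigma$-compact group is a topological sum of copies of an open $\sigma$-compact subgroup. Hence Theorem \ref{thm:B} has the following consequence, which contains Theorem \ref{Pasynkov}.

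\begin{corollary}
$\dim G=\ind G=\Ind G$ for every locally $\sigma$-compact group $G$.
\end{corollary}

Montgomery and Zippin \cite{MZ} proved that finite-dimensional, locally connected, locally compact groups are Lie. Local compactness can now be weakened.

\begin{corollary}\label{cor:Lie}
A topological group $G$ is a Lie group if and only if it is locally $\sigma$-compact, locally connected and $\ind G<\infty$.
\end{corollary}

\begin{proof}
Necessity is clear. For sufficiency, apply Theorem \ref{thm:B} to an open $\sigma$-compact subgroup. The space $Z$ is locally connected and zero-dimensional, so it is discrete. Thus $G$ is locally Euclidean, and it is Lie by Theorem \ref{GP}.
\end{proof}

The logarithmic law for the dimension of a product fails for compact metric spaces, as Pontryagin showed; see \cite{EnD}. It holds for $\sigma$-compact groups.

\begin{corollary}
$\cdim(G\times H)=\cdim G+\cdim H$ for all topological groups $G$ and $H$. In particular, $\dim(G\times H)=\dim G+\dim H$ if both groups are $\sigma$-compact.
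\end{corollary}

\begin{proof}
We may assume that both summands are finite. A product of two punctiform spaces is punctiform, so Theorem \ref{thm:A} and Lemma \ref{converse} apply. The last assertion follows from \eqref{cdim=dim}.
\end{proof}

The remaining corollaries concern groups that need not be $\sigma$-compact.

\begin{corollary}\label{cor:compact}
Let $G$ be a topological group with $\cdim G<\infty$.
\begin{itemize}
\item[(i)] Either $G$ is punctiform, or there is a non-trivial continuous homomorphism $\R\to G$.
\item[(ii)] Every compact $K\subseteq G$ satisfies $\dim K=\ind K=\Ind K$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) If $G$ is not punctiform, then $\cdim G\ge1$, so the group $L$ in Theorem \ref{thm:A} is non-trivial.

(ii) The subgroup generated by $K$ is $\sigma$-compact, and it is finite-dimensional by \eqref{cdim=dim}. Apply Theorem \ref{thm:C}.
\end{proof}

In particular, Lokucievski\u\i's space embeds in no finite-dimensional group. Item (i) fails for infinite-dimensional $\sigma$-compact groups (Example \ref{ex:Boolean}).

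\begin{corollary}
If the homeomorphism group $H(X)$ of a compact metric space $X$ is finite-dimensional in the compact-open topology, then it is punctiform.
\end{corollary}

\begin{proof}
Otherwise $X$ admits a non-trivial flow, by Corollary \ref{cor:compact}(i). Keesling \cite{Kee} proved that $H(X)$ is then homeomorphic to $H(X)\times\ell_2$, which is infinite-dimensional.
\end{proof}

\section{Small continua lie in one compact set}\label{sec:trap}

In this section $H^*$ denotes the \v Cech cohomology of compact Hausdorff pairs with integer coefficients. Besides the exact sequence of a triple, we use the following properties; see \cite[Chapter 6]{Spa} and the appendix of \cite{Nag}.

\begin{fact}\label{cohomology}
Let $X$ be a non-empty compact Hausdorff space.
\begin{itemize}
\item[(a)] For closed $M,F\subseteq X$, the restriction $H^*(M\cup F,F)\to H^*(M,M\cap F)$ is an isomorphism.
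\item[(b)] If a class in $H^*(X,A)$ vanishes on the intersection of a downward directed family of closed subpairs of $(X,A)$, then it vanishes on some member of the family.
\item[(c)] If $\dim X=n<\infty$, then $H^m(X,A)=0$ for all $m>n$ and all closed $A\subseteq X$, while $H^n(X,A)\ne0$ for some closed $A\subseteq X$.
\end{itemize}
\end{fact}

A statement of the following kind is at the heart of \cite{BZ}, and its ancestor for arcs is in \cite{GP}. We claim no novelty for it, but we prove it in the form we need.

\begin{proposition}\label{trap}
If $\cdim G<\infty$, then there are a neighbourhood $V$ of $e$ and a compact set $Q\subseteq G$ such that every continuum $C$ with $e\in C\subseteq V$ is contained in $Q$.
\end{proposition}

\begin{proof}
Let $n=\cdim G$. Choose a compact $K\subseteq G$ with $\dim K=n$, a closed $A\subseteq K$ and a non-zero class in $H^n(K,A)$. By Fact \ref{cohomology}(b) and Zorn's lemma, there is a minimal closed set $M$ with $A\subseteq M\subseteq K$ such that the restriction $\alpha\in H^n(M,A)$ of this class is non-zero. Clearly $M\neq A$. Fix $x\in M\setminus A$, and put
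\[
V=x^{-1}(G\setminus A),\qquad Q=x^{-1}M.
\]

Let $C$ be a continuum with $e\in C\subseteq V$, and suppose that $c_0\in C\setminus Q$. Then $x$ lies in neither of the compact sets $AC^{-1}$ and $Mc_0^{-1}$. Choose an open neighbourhood $U$ of $x$ missing both. Thus $U$ is a hole in the translate $Mc_0^{-1}$. Put $Y=MC^{-1}$ and $F=Y\setminus U$. These sets are compact, $M\subseteq Y$ and $\dim Y\le n$.

The set $M\cap F$ is a proper closed subset of $M$ containing $A$. By minimality, $\alpha$ vanishes on $(M\cap F,A)$. The exact sequence of the triple $(M,M\cap F,A)$ shows that $\alpha$ comes from $H^n(M,M\cap F)$. By Fact \ref{cohomology}(a),(c), the triple $(Y,M\cup F,F)$ gives an exact sequence
\[
H^n(Y,F)\longrightarrow H^n(M,M\cap F)\longrightarrow H^{n+1}(Y,M\cup F)=0.
\]
Hence $\alpha$ is the restriction of some $\gamma\in H^n(Y,F)$.

Since $AC^{-1}\subseteq F$, the formula $r(m,c)=mc^{-1}$ defines a map of pairs $r:(M\times C,A\times C)\to(Y,F)$. Write $r_c=r(\cdot,c)$, and let $\pi:M\times C\to M$ be the projection. For $c\in C$, the class $r^*\gamma-\pi^*r_c^*\gamma$ vanishes on $(M\times\{c\},A\times\{c\})$. By Fact \ref{cohomology}(b), it vanishes on $(M\times N,A\times N)$ for some closed neighbourhood $N$ of $c$ in $C$. So the function $c\mapsto r_c^*\gamma$ is locally constant, and therefore constant on $C$.

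However, $r_e^*\gamma=\alpha\ne0$, while $r_{c_0}^*\gamma=0$ because $r_{c_0}(M)\subseteq F$. This contradiction shows that $C\subseteq Q$.
\end{proof}

\section{Splitting off the Euclidean directions}\label{sec:slice}

The first lemma is taken from \cite{GP}.

\begin{lemma}\label{path:component}
If $\cdim G<\infty$, then there are a connected Lie group $L$ and a continuous injective homomorphism $j:L\to G$ onto the path component of $e$ with the following property. For every path $\gamma$ in $G$, every parameter $t_0$ and every neighbourhood $B$ of $e$ in $L$,
\begin{equation}\label{paths}
\gamma(t)\in j(B)\gamma(t_0)\quad\text{for all $t$ sufficiently close to $t_0$.}
\end{equation}
\end{lemma}

\begin{proof}
For an open neighbourhood $U$ of $e$, let $p(U)$ be the path component of $e$ in $U$. We have
\[
p(U)p(U')\subseteq p(UU'),\qquad p(U)^{-1}=p(U^{-1}),\qquad gp(U)g^{-1}=p(gUg^{-1}).
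\]
So the sets $p(U)$ form a base at $e$ for a finer group topology on $G$. Denote the resulting group by $G^p$.

If a path $\gamma$ in $G$ maps an interval $J\ni t_0$ into $U\gamma(t_0)$, then it maps $J$ into $p(U)\gamma(t_0)$. Hence every path in $G$ is continuous in $G^p$, and $G^p$ is locally path-connected. The two topologies agree on compact subsets of $G^p$, so $\cdim G^p<\infty$. By Theorem \ref{GP}, $G^p$ is a Lie group. Let $L$ be its identity component and $j$ the inclusion. Since $L$ is open in $G^p$, \eqref{paths} follows.
\end{proof}

Next we construct a transversal to $j(L)$, which need not be closed in $G$. Smoothing along orbits is the usual tool for this purpose; compare \cite{Pal}.

\begin{lemma}\label{slice}
Let $j:L\to G$ be a continuous injective homomorphism from a $k$-dimensional Lie group to a topological group. Then there are an open neighbourhood $B$ of $e$ in $L$ homeomorphic to $\R^k$ and a set $S$ with $e\in S\subseteq G$ such that $(b,s)\mapsto j(b)s$ is a homeomorphism of $B\times S$ onto an open subset of $G$.
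\end{lemma}

\begin{proof}
For $k=0$ take $B=\{e\}$ and $S=G$. Let $k\ge1$, let $\varphi$ be a chart of $L$ at $e$, and let $N$ be a compact neighbourhood of $e$ in its domain. The map $j$ embeds $N$ as a compact subset of the Tychonoff space $G$. Hence there is a continuous $f:G\to\R^k$ with $f\circ j=\varphi$ on $N$.

Fix a right Haar measure on $L$ and a smooth compactly supported function $\psi\ge0$ on $L$ with integral $1$. Define $F(x)=\int_L\psi(l)f(j(l)x)\,dl$ for $x\in G$. Then
\[
F(j(b)x)=\int_L\psi(lb^{-1})f(j(l)x)\,dl\qquad(b\in L,\ x\in G).
\]
This function is smooth in $b$. Both it and its derivative in $b$ are jointly continuous in $(b,x)$. If the support of $\psi$ is close enough to $e$, then $F(j(b))=\int_L\psi(l)\varphi(lb)\,dl$ for $b$ near $e$. The derivative of this map at $e$ is then close to that of $\varphi$, so it is invertible. Fix such a $\psi$, and subtract a constant from $F$ so that $F(e)=0$.

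Apply the implicit function theorem to $(b,x)\mapsto F(j(b)^{-1}x)$. Its proof by the contraction principle allows the parameter $x$ to range over any topological space. We obtain open neighbourhoods $B_1$ of $e$ in $L$ and $W$ of $e$ in $G$ such that, for each $x\in W$, exactly one $\beta(x)\in B_1$ satisfies $F(j(\beta(x))^{-1}x)=0$. Moreover, $\beta$ is continuous. Put $\sigma(x)=j(\beta(x))^{-1}x$.

Choose an open coordinate ball $B\subseteq B_1$ around $e$ and an open neighbourhood $W'$ of $e$ in $G$ with $j(B)W'\subseteq W$. Let
\[
S=W'\cap F^{-1}(0),\qquad O=\{x\in W:\beta(x)\in B,\ \sigma(x)\in W'\}.
\]
The set $O$ is open. If $(b,s)\in B\times S$, then uniqueness gives $\beta(j(b)s)=b$ and $\sigma(j(b)s)=s$, so $j(b)s\in O$. Conversely, every $x\in O$ equals $j(\beta(x))\sigma(x)$ with $(\beta(x),\sigma(x))\in B\times S$. Thus $(\beta,\sigma):O\to B\times S$ is a continuous inverse of our map.
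\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proof}

We need two results on compact groups and semigroups.

\begin{fact}\label{semigroups}
\begin{itemize}
\item[(a)] A compact Hausdorff semigroup with jointly continuous multiplication and two-sided cancellation is a topological group \cite{Num}.
\item[(b)] A non-trivial compact connected group has a non-trivial continuous one-parameter subgroup \cite{HM}.
\end{itemize}
\end{fact}

Let $\cdim G=n<\infty$. Take $L$ and $j$ from Lemma \ref{path:component}, and then $B$ and $S$ from Lemma \ref{slice}. Let $O=j(B)S$, and let $\sigma:O\to S$ be the continuous retraction $j(b)s\mapsto s$. Note that $S$ is closed in $O$. It suffices to prove that $S$ is punctiform, since Lemma \ref{converse} then gives $\dim L=n$.

\begin{claim}\label{no:paths}
Every path in $S$ is constant. Consequently, $\sigma$ is constant along every path in $O$.
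\end{claim}

\begin{proof}
Let $\gamma$ be a path in $S$. By \eqref{paths}, $\gamma(t)=\sigma(\gamma(t))=\gamma(t_0)$ for $t$ close to $t_0$. So $\gamma$ is locally constant, hence constant.
\end{proof}

We now introduce a multiplication on $S$ near $e$. Choose a path-connected open neighbourhood $B'$ of $e$ in $B$ and an open neighbourhood $S'$ of $e$ in $S$ so small that $U=j(B')S'$ satisfies
\[
(U\cup U^{-1})(U\cup U^{-1})\subseteq O.
\]
Each $x\in U$ is joined to $\sigma(x)\in S'$ by a path in $U$. Translating such paths and using Claim \ref{no:paths}, we get
\begin{equation}\label{sigma}
\sigma(xy)=\sigma(\sigma(x)y)=\sigma(x\sigma(y))\qquad\text{for all }x,y\in U.
\end{equation}
Define a continuous map $S'\times S'\to S$ by $s*t=\sigma(st)$. Clearly $s*e=e*s=s$. Fix an open neighbourhood $T\subseteq S'$ of $e$ in $S$ with $TT\subseteq U$. Then $T*T\subseteq S'$.

\begin{claim}\label{local:group}
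Let $s,t,u\in T$. Then $(s*t)*u=s*(t*u)$. If $s*u=t*u$ or $u*s=u*t$, then $s=t$.
\end{claim}

\begin{proof}
By \eqref{sigma}, both triple products equal $\sigma(stu)$. Suppose that $s*u=t*u$. Then $su$ and $tu$ are joined by paths in $U$ to the same point. Multiplying by $u^{-1}$ on the right, we obtain a path from $s$ to $t$ in $UU^{-1}\subseteq O$. So $s=t$ by Claim \ref{no:paths}. The other case is symmetric.
\end{proof}

\begin{claim}\label{no:subgroups}
If $H$ is a continuum with $e\in H\subseteq T$ and $H*H\subseteq H$, then $H=\{e\}$.
\end{claim}

\begin{proof}
By Claim \ref{local:group} and Fact \ref{semigroups}(a), $(H,*)$ is a compact connected group. It has no non-constant paths by Claim \ref{no:paths}, so it is trivial by Fact \ref{semigroups}(b).
\end{proof}

The next claim adapts Gleason's construction of arcs in locally compact groups \cite{Gl}. The space $S$ need not be locally compact, but Proposition \ref{trap} supplies all the compactness that the construction requires.

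\begin{claim}\label{no:continua}
No non-degenerate continuum in $S$ contains $e$.
\end{claim}

\begin{proof}
Let $V$ and $Q$ be as in Proposition \ref{trap}. Since $S$ is closed in the open set $O$, the point $e$ has arbitrarily small neighbourhoods in $S$ that are closed in $G$. Choose two of them, $R$ and $R_1$, with
\[
R\subseteq R_1\subseteq T\cap V\quad\text{and}\quad R*R\subseteq R_1.
\]
The compact set $P=Q\cap R_1\subseteq T$ contains every continuum $C$ with $e\in C\subseteq R_1$.

Assume that the claim fails. Let $\mathcal W$ be the set of neighbourhoods of $e$ in $S$ contained in $R$, directed by reverse inclusion. For each $W\in\mathcal W$, use Fact \ref{bumping} to choose a non-degenerate continuum $D_W$ with $e\in D_W\subseteq W$. Put $D_W^0=\{e\}$, and define $D_W^{m+1}=D_W^m*D_W$ as long as $D_W^m\subseteq R$. These sets form an increasing sequence of continua in $R_1$ containing $e$, so they all lie in $P$. Claim \ref{local:group} and induction on $b$ give
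\begin{equation}\label{powers}
D_W^a*D_W^b=D_W^{a+b}\quad\text{whenever the right-hand side is defined.}
\end{equation}

\smallskip
\emph{Step 1: the powers leave $R$.} Suppose that $D_W^m\subseteq R$ for all $m$. Then the closure $H$ of $\bigcup_m D_W^m$ is a non-degenerate continuum in $P$, and $H*H\subseteq H$ by \eqref{powers}. This contradicts Claim \ref{no:subgroups}. Hence there is a least $m_W$ with $D_W^{m_W}\not\subseteq R$. Since $*$ is continuous and $e*e=e$, we have $m_W\to\infty$ along $\mathcal W$.

Choose points $x_{W,0}=e,\ x_{W,1},\dots,x_{W,m_W}$ with $x_{W,i+1}\in x_{W,i}*D_W$ and $x_{W,m_W}\notin R$. Then $x_{W,i}\in D_W^i\subseteq P$, and associativity gives
\begin{equation}\label{increments}
x_{W,i'}\in x_{W,i}*D_W^{i'-i}\qquad(0\le i\le i'\le m_W).
\end{equation}
Fix an ultrafilter $\mathcal U$ on $\mathcal W$ containing all tails. Define $\gamma:[0,1]\to P$ by
\[
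\gamma(t)=\lim_{\mathcal U}x_{W,\lfloor tm_W\rfloor}.
\]
Then $\gamma(0)=e$, while $\gamma(1)$ is not in the interior of $R$ in $S$. So $\gamma$ is not constant. We shall contradict Claim \ref{no:paths} by showing that $\gamma$ is continuous.

\smallskip
\emph{Step 2: short products are small.} The subcontinua of $P$ form a compact Hausdorff space in the Vietoris topology. For $0<\varepsilon<1$, let $E_\varepsilon$ be the $\mathcal U$-limit of the continua $D_W^{\lfloor\varepsilon m_W\rfloor}$ in this space. Explicitly, $y\in E_\varepsilon$ if and only if each neighbourhood of $y$ meets $D_W^{\lfloor\varepsilon m_W\rfloor}$ for $\mathcal U$-almost all $W$.

The continua $E_\varepsilon$ contain $e$ and increase with $\varepsilon$. From \eqref{powers}, the inequality $2\lfloor\varepsilon m_W\rfloor\le\lfloor2\varepsilon m_W\rfloor$ and the continuity of $*$, we get
\[
E_\varepsilon*E_\varepsilon\subseteq E_{2\varepsilon}\qquad(0<\varepsilon<1/2).
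\]
Therefore $H=\bigcap_\varepsilon E_\varepsilon$ is a continuum in $P$ with $e\in H$ and $H*H\subseteq H$. By Claim \ref{no:subgroups}, $H=\{e\}$. By compactness,
\begin{equation}\label{shrinking}
\text{every neighbourhood of $e$ contains $E_\varepsilon$ for all small $\varepsilon$.}
\end{equation}

\smallskip
\emph{Step 3: continuity.} Let $0\le t\le t'\le1$ and $t'-t<\varepsilon<1$. Since $m_W\to\infty$, we have
\[
\lfloor t'm_W\rfloor-\lfloor tm_W\rfloor\le\lfloor\varepsilon m_W\rfloor
\]
for $\mathcal U$-almost all $W$. For these $W$, \eqref{increments} gives $y_W\in D_W^{\lfloor\varepsilon m_W\rfloor}$ with $x_{W,\lfloor t'm_W\rfloor}=x_{W,\lfloor tm_W\rfloor}*y_W$. The points $y_W$ have a $\mathcal U$-limit in $P$, and it belongs to $E_\varepsilon$. Hence
\begin{equation}\label{modulus}
\gamma(t')\in\gamma(t)*E_\varepsilon.
\end{equation}

Now let $t_i\to t$ be a net in $[0,1]$ with $\gamma(t_i)\to z\in P$. After passing to a subnet, either all $t_i\ge t$ or all $t_i\le t$. By \eqref{modulus} and \eqref{shrinking}, there are points $y_i\to e$ in $P$ such that eventually $\gamma(t_i)=\gamma(t)*y_i$ in the first case, and $\gamma(t)=\gamma(t_i)*y_i$ in the second. In both cases $z=\gamma(t)$. Thus $\gamma$ has a closed graph. As $P$ is compact, $\gamma$ is continuous, which is the desired contradiction.
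\end{proof}

Finally, suppose that $D\subseteq S$ is a non-degenerate continuum, and let $s\in D$. By Fact \ref{bumping}, we may assume that $D\subseteq Os$. Then $\sigma(Ds^{-1})$ is a continuum in $S$ containing $e$, so it equals $\{e\}$ by Claim \ref{no:continua}. This means that $D\subseteq j(B)s$, whence $D=\sigma(D)=\{s\}$, a contradiction. So $S$ is punctiform, and Theorem \ref{thm:A} is proved. \qed

\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:dim}

We first show that $\sigma$-compactness makes the transversal zero-dimensional.

\begin{lemma}\label{zero:slice}
Let $G$ be a $\sigma$-compact group with $\dim G=n<\infty$. Then the set $S$ in Theorem \ref{thm:A} can be replaced by a zero-dimensional set $Z$ that is closed in $G$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:A} applies by \eqref{cdim=dim}. Choose a neighbourhood $R$ of $e$ in $S$ that is closed in $G$. It is $\sigma$-compact and punctiform, so it is zero-dimensional by Fact \ref{dim:facts}. Let $Z$ be a clopen neighbourhood of $e$ in $R$ contained in the interior of $R$ in $S$. Then $Z$ is closed in $G$ and open in $S$, as required.
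\end{proof}

The sum theorem for $\Ind$ fails even for compact spaces, so the local picture does not bound $\Ind$ directly. We use the method of decomposing maps, which goes back to Zarelua \cite{Zar} and Pasynkov.

\begin{definition}
A continuous map $f:X\to Y$ is \emph{decomposing} if, for every $x\in X$ and every neighbourhood $U$ of $x$, there are an open $V\subseteq Y$ and a clopen subset $N$ of $f^{-1}(V)$ with $x\in N\subseteq U$.
\end{definition}

Restrictions of decomposing maps are decomposing. If $g$ and $h$ are continuous and $h\circ g$ is decomposing, then so is $g$. The next lemma is known, and we recall its short proof.

\begin{lemma}\label{decomposing}
If a regular Lindel\"of space $X$ has a decomposing map $f$ to a separable metrizable space $Y$, then $\Ind X\le\dim Y$.
\end{lemma}

\begin{proof}
We may assume that $m=\dim Y$ is finite, and we use induction on $m$. The case $m=-1$ is trivial. Let $m\ge0$, and let $E$ and $F$ be disjoint closed subsets of $X$.

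Given $x\in X$, choose an open $V\subseteq Y$ and a clopen subset $N\ni x$ of $f^{-1}(V)$ that misses $E$ or misses $F$. Choose an open $V_x\ni f(x)$ with $\overline{V_x}\subseteq V$ and $\dim\Bd V_x\le m-1$. The set $N_x=N\cap f^{-1}(V_x)$ is open, and it lies in the closed set $N\cap f^{-1}(\overline{V_x})$. Hence $\overline{N_x}$ misses $E$ or $F$, and $\Bd N_x\subseteq f^{-1}(\Bd V_x)$.

Select a countable subcover $\{N_i:i\in\N\}$ of $\{N_x:x\in X\}$, with corresponding sets $V_i$. Let $I=\{i:\overline{N_i}\cap F=\emptyset\}$ and $J=\N\setminus I$, and put
\[
O_E=\bigcup_{i\in I}\Bigl(N_i\setminus\bigcup_{l\in J,\ l<i}\overline{N_l}\Bigr),\qquad
O_F=\bigcup_{i\in J}\Bigl(N_i\setminus\bigcup_{l\in I,\ l<i}\overline{N_l}\Bigr).
\]
These are disjoint open sets containing $E$ and $F$, respectively. If $x$ lies in no $\Bd N_i$, then the least $i$ with $x\in N_i$ witnesses that $x\in O_E\cup O_F$. So $f$ maps the partition $X'=X\setminus(O_E\cup O_F)$ into $Y'=\bigcup_i\Bd V_i$. By Fact \ref{dim:facts}(b), $\dim Y'\le m-1$. The inductive hypothesis applied to $f:X'\to Y'$ gives $\Ind X'\le m-1$. Hence $\Ind X\le m$.
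\end{proof}

\begin{lemma}\label{group:map}
Every $\sigma$-compact group $G$ with $\dim G<\infty$ has a decomposing map to a compact metrizable space.
\end{lemma}

\begin{proof}
Let $j$, $B$ and $Z$ be as in Theorem \ref{thm:A} and Lemma \ref{zero:slice}, and let $O=j(B)Z$. Let $B^+=B\cup\{\infty\}$ be the one-point compactification of $B$. Define $f:G\to B^+$ by $f(j(b)z)=b$ on $O$ and $f=\infty$ elsewhere.

The preimage of an open subset of $B$ is open. The preimage of a compact set $K\subseteq B$ is $j(K)Z$, which is closed because it is the product of a compact set and a closed set. Thus $f$ is continuous.

Each point of $O$ has arbitrarily small neighbourhoods $j(V)Z'$ with $V$ open in $B$ and $Z'$ clopen in $Z$. Such a set is clopen in $f^{-1}(V)=j(V)Z$. So $f$ satisfies the definition of a decomposing map at every point of $O$. Cover $G$ by countably many translates $Og_i$. Then $x\mapsto(f(xg_i^{-1}))_{i\in\N}$ is a decomposing map from $G$ to $(B^+)^\N$.
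\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:C}.}
Restrict the map from Lemma \ref{group:map} to $X$. By Fact \ref{dim:facts}(d), the restriction factors through a continuous map $g:X\to Y$, where $Y$ is compact metrizable and $\dim Y\le\dim X$. The map $g$ is decomposing, so $\Ind X\le\dim X$ by Lemma \ref{decomposing}. Fact \ref{dim:facts}(a) completes the proof. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:B}.}
If $\dim G=\infty$, then all three dimensions are infinite by Fact \ref{dim:facts}(a). Otherwise they agree by Theorem \ref{thm:C} with $X=G$. Lemma \ref{zero:slice} gives (i)$\to$(ii), while (ii)$\to$(i) follows from Lemma \ref{converse} and \eqref{cdim=dim}. \qed

\section{Examples marking the limits of the results}

The three groups below are of familiar types.

\begin{example}\label{ex:line}
\emph{A path-connected, one-dimensional $\sigma$-compact group need not be Lie.} Let $G$ be a dense one-parameter subgroup of $\T^2$ with the subspace topology. It is a countable union of arcs, so $\dim G=1$. As a proper dense subgroup, it is not locally compact. Here $L=\R$, and $j$ is a bijection but not a homeomorphism. In particular, ``locally connected'' cannot be replaced by ``path-connected'' in Corollary \ref{cor:Lie}.
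\end{example}

\begin{example}\label{ex:plane}
\emph{The plane has a connected, locally connected subgroup $G\ne\{0\}$ with $\cdim G=0$.} Fix a non-zero $p\in\R^2$, and list the non-degenerate plane continua as $\{K_\alpha:\alpha<\mathfrak c\}$. Recursively choose $x_\alpha\in K_\alpha$ outside the $\Q$-span of $\{p\}\cup\{x_\beta:\beta<\alpha\}$. The group $G$ generated by these points meets every non-degenerate continuum and misses $p$.

A relatively closed set separating an open disc contains a non-degenerate continuum. So the dense set $G$ meets every open disc in a connected set. If $G$ contained a line $\ell$ through $0$, then it would contain $p$, because it meets $p+\ell$. Hence $G$ is punctiform by Corollary \ref{cor:compact}(i).

For this group, the set $S$ in Theorem \ref{thm:A} is a neighbourhood of $0$ and is not zero-dimensional. The example also shows that local $\sigma$-compactness cannot be omitted from Corollary \ref{cor:Lie}.
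\end{example}

\begin{example}\label{ex:Boolean}
\emph{A non-trivial path-connected $\sigma$-compact group may have no non-trivial one-parameter subgroups.} Consider the measurable subsets of $[0,1]$ modulo null sets, with symmetric difference as the operation and Lebesgue measure as the norm. Let $G$ be the subgroup generated by the arc $\{[0,t]:0\le t\le1\}$. It is $\sigma$-compact and path-connected. Since $G$ has exponent $2$, every homomorphism $\R\to G$ is trivial.
\end{example}

\section{Open questions}

Theorem \ref{thm:A} holds for all groups of finite compact dimension. Beyond it, we used $\sigma$-compactness mainly to pass from a punctiform transversal to a zero-dimensional one. By Shakhmatov's example, the Lindel\"of property is too weak for the coincidence of dimensions. This suggests testing the covering properties in between.

\begin{question}
Do $\dim$, $\ind$ and $\Ind$ coincide for topological groups with the Hurewicz covering property? What about the Menger property?
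\end{question}

Our transversal is only a local group, whereas the zero-dimensional obstructions in \cite{DS} are closed subgroups. We do not know whether one can always be obtained from the other.

\begin{question}
Let $G$ be a finite-dimensional $\sigma$-compact group all of whose closed zero-dimensional subgroups are discrete. Must $G$ be a Lie group?
\end{question}

\begin{thebibliography}{99}

\bibitem{AvM} A.~V.~Arhangel'skii and J.~van Mill, Some aspects of dimension theory for topological groups, \textsl{Indag. Math.} 29 (2018), 202--225.

\bibitem{BZ} T.~Banakh and L.~Zdomskyy, Closed locally path-connected subspaces of finite-dimensional groups are locally compact, \textsl{Topology Proc.} 36 (2010); arXiv:1510.03604.

\bibitem{DSprob} D.~Dikranjan and D.~Shakhmatov, Selected topics from the structure theory of topological groups, in: \textsl{Open Problems in Topology II}, Elsevier (2007), 389--406.

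\bibitem{DS} D.~Dikranjan and D.~Shakhmatov, Characterizing Lie groups by controlling their zero-dimensional subgroups, \textsl{Forum Math.} 30 (2018). Statement numbers refer to the arXiv version of May 2017.

\bibitem{EnG} R.~Engelking, \textsl{General Topology}, Heldermann, Berlin (1989).

\bibitem{EnD} R.~Engelking, \textsl{Theory of Dimensions, Finite and Infinite}, Heldermann, Lemgo (1995).

\bibitem{Gl} A.~M.~Gleason, Arcs in locally compact groups, \textsl{Proc. Nat. Acad. Sci. U.S.A.} 36 (1950), 663--667.

\bibitem{GP} A.~M.~Gleason and R.~S.~Palais, On a class of transformation groups, \textsl{Amer. J. Math.} 79 (1957), 631--648.

\bibitem{HM} K.~H.~Hofmann and S.~A.~Morris, \textsl{The Structure of Compact Groups}, 2nd ed., de Gruyter, Berlin (2006).

\bibitem{Kee} J.~Keesling, Using flows to construct Hilbert space factors of function spaces, \textsl{Trans. Amer. Math. Soc.} 161 (1971), 1--24.

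\bibitem{MZ} D.~Montgomery and L.~Zippin, \textsl{Topological Transformation Groups}, Interscience, New York (1955).

\bibitem{Nag} K.~Nagami, \textsl{Dimension Theory}, with an appendix by Y.~Kodama, Academic Press, New York (1970).

\bibitem{Num} K.~Numakura, On bicompact semigroups, \textsl{Math. J. Okayama Univ.} 1 (1952), 99--108.

\bibitem{Pal} R.~S.~Palais, On the existence of slices for actions of non-compact Lie groups, \textsl{Ann. of Math.} 73 (1961), 295--323.

\bibitem{Pas} B.~A.~Pasynkov, On the coincidence of various definitions of dimensionality for locally bicompact groups, \textsl{Dokl. Akad. Nauk SSSR} 132 (1960), 1035--1037.

\bibitem{Sh89} D.~B.~Shakhmatov, A problem of coincidence of dimensions in topological groups, \textsl{Topology Appl.} 33 (1989), 105--113.

\bibitem{Sh90} D.~B.~Shakhmatov, Imbeddings into topological groups preserving dimensions, \textsl{Topology Appl.} 36 (1990), 181--204.

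\bibitem{Sip} O.~V.~Sipacheva, Nonequality of dimensions for metric groups, arXiv:math/0606146.

\bibitem{Spa} E.~H.~Spanier, \textsl{Algebraic Topology}, McGraw-Hill, New York (1966).

\bibitem{Zar} A.~V.~Zarelua, On a theorem of Hurewicz, \textsl{Mat. Sb.} 60 (1963), 17--28.

\end{thebibliography}

\end{document}
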